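\documentclass[11pt,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint,enumerate,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ind}{\mathbf{1}}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Reg}{Reg}
\DeclareMathOperator{\Sing}{Sing}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theo]{Remark}

\title[Regularity of optimal partitions]{Regularity of optimal partitions\\ for integral cost functionals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

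\begin{abstract}
We study partitions of a domain $D\subset\R^d$ that optimize a monotone function of the integrals $\int j_i(x,u_i)\,dx$, where $u_i$ solves $-\Delta u_i+b_i\cdot\nabla u_i=f_i>0$ in the $i$-th cell and vanishes on its boundary. An example is the optimization of the mean exit times of a non-reversible diffusion. The optimality condition couples each $u_i$ with an adjoint state $v_i$, so the Almgren and Weiss monotonicity formulas are not available.

We prove, in every dimension, that the optimal cells are open, that the states are locally Lipschitz, and that the interface has locally finite area and is $C^\infty$ outside a closed set of Minkowski dimension at most $d-2$. Since nothing is known in advance about the geometry of the cells, we replace the boundary Harnack principle by an ergodic argument. It shows that $u_i/v_i$ is asymptotically locally constant at almost every scale, and this restores the monotonicity formulas in the limit.
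\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $D\subset\R^d$ be a bounded open set and let $N\ge2$. We are concerned with the interfaces that appear in optimal partition problems
$$\min\big\{\mathcal F(A_1,\dots,A_N)\ :\ A_i\subset D,\ A_i\cap A_l=\emptyset\ \text{ for } i\neq l\big\},$$
where the cost depends on each cell through an elliptic equation with Dirichlet conditions. For a large class of monotone costs, Bucur, Buttazzo and Henrot \cite{BBH} showed that a minimizer exists among quasi-open sets. What is known about its regularity depends on the type of cost.

\medskip
The best understood costs are the \emph{spectral} ones, such as $\sum_i\lambda_1(A_i)$. By the work of Conti--Terracini--Verzini \cite{CTV} and Caffarelli--Lin \cite{CL07,CL08}, the eigenfunctions are Lipschitz and the interface is regular outside a set of dimension $d-2$. Tavares and Terracini \cite{TT} extended this description to critical configurations, and higher eigenvalues were treated in \cite{RTT,TZ}. Finer results on the singular set can be found in \cite{Alper} and in the survey \cite{OV}. Recently, Fioravanti, Soave and Tortone \cite{FST} developed the corresponding theory for the \emph{torsional energy}. In all these problems the interface is stationary for a Dirichlet energy, and the analysis rests on the resulting monotonicity formulas.

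\medskip
Here we consider the \emph{integral} costs of optimal control. For a quasi-open set $A\subset D$, let $u_{i,A}$ be the weak solution of
\begin{equation}\label{e:state}
-\Delta u+b_i\cdot\nabla u=f_i\quad\text{in }A,\qquad u\in H^1_0(A),
\end{equation}
and set $J_i(A):=\int_Dj_i(x,u_{i,A})\,dx$. The problem is
\begin{equation}\label{e:problem}
\min\Big\{G\big(J_1(A_1),\dots,J_N(A_N)\big)\ :\ A_i\subset D\ \text{quasi-open and pairwise disjoint}\Big\}.
\end{equation}
For instance, if $f_i=1$, then $u_{i,A}(x)$ is the expected time that the diffusion generated by $\Delta-b_i\cdot\nabla$ needs to leave $A$ from $x$. With $j_i(x,s)=s$ and $G(t)=\sum_i1/t_i$, one looks for $N$ cells that all retain the diffusion for a long time.

For a single set with a volume penalization, affine integral costs were studied in \cite{BMMTV}. For partitions, we know of no regularity result for \eqref{e:problem} beyond the case of energies. We show that the optimal partitions have the same structure as the spectral ones, in the following sense.

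\begin{defi}\label{d:regular}
A family of disjoint open sets $\Omega_1,\dots,\Omega_N\subset D$ is a \emph{regular partition of $D$} if the interface $\Gamma:=D\setminus\bigcup_i\Omega_i$ has locally finite $\HH^{d-1}$ measure and is the disjoint union of two sets $\Reg(\Gamma)$ and $\Sing(\Gamma)$ such that:
\begin{itemize}
\item near each point of $\Reg(\Gamma)$, the set $\Gamma$ is a $C^\infty$ hypersurface separating two different cells;
\item $\Sing(\Gamma)$ is closed in $D$, and its intersection with any compact subset of $D$ has upper Minkowski dimension at most $d-2$.
\end{itemize}
\end{defi}

\begin{theo}\label{t:main}
Let $d\ge2$, $N\ge2$, and let $D\subset\R^d$ be a bounded open set. Assume that, for $i=1,\dots,N$:
\begin{enumerate}[\rm(a)]
\item $b_i\in C^\infty(\R^d;\R^d)$, $f_i\in C^\infty(\R^d)$ and $f_i>0$;
\item $j_i\in C^\infty(\R^d\times\R)$, $j_i(x,0)=0$ and $\partial_sj_i(x,s)>0$ for $s\ge0$;
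\item $G:[0,\infty)^N\to\R\cup\{+\infty\}$ is continuous, non-increasing in each variable and finite on $(0,\infty)^N$; on the set $\{G<+\infty\}$ it is of class $C^1$ and $\partial_iG<0$.
\end{enumerate}
Then every solution of \eqref{e:problem} coincides, up to sets of zero capacity, with a regular partition of $D$, and its state functions are locally Lipschitz in $D$.
\end{theo}
\begin{proof}
Proposition \ref{p:lip} gives the Lipschitz continuity, and hence the openness of the cells. The sets $\Reg(\Gamma)$ and $\Sing(\Gamma)$ are introduced in Section \ref{s:decomposition}. The first is relatively open and smooth by Theorem \ref{t:reg} and Proposition \ref{p:smooth}. The estimates on $\Sing(\Gamma)$ and on $\HH^{d-1}(\Gamma)$ are Theorem \ref{t:sing}.
\end{proof}

\begin{remark}[On the dimension of the singular set]
The bound $d-2$ holds in particular for the Hausdorff dimension. It is the dimension of a triple junction, and it agrees with the bound known for spectral partitions.
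\end{remark}

\begin{remark}[On the assumptions]
The drifts need not be small or of gradient form, and no relation is imposed between $f_i$ and $j_i$. The strict positivity of $f_i$ and $\partial_sj_i$ is essential to our proof, since it yields a quadratic lower bound for the states. Thus the theorem does not cover costs such as $\int u_i^2$, or principal eigenvalues of operators with drift. All our results are interior.
\end{remark}

\begin{remark}[On existence]
Solutions of \eqref{e:problem} exist by the argument of \cite{BBH}. Along a minimizing sequence, the states subconverge weakly in $H^1_0(D)$ and a.e.\ to subsolutions $w_i\ge0$ with disjoint supports (see Lemma \ref{l:states}). By comparison, $w_i\le u_{i,\{w_i>0\}}$, so the sets $\{w_i>0\}$ form an optimal partition.
\end{remark}

\subsection{Adjoint states and the condition on the interface}
For the rest of the paper we fix a solution $(\Omega_1,\dots,\Omega_N)$ of \eqref{e:problem} and we write
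$$u_i:=u_{i,\Omega_i},\qquad \lambda_i:=-\partial_iG\big(J_1(\Omega_1),\dots,J_N(\Omega_N)\big)>0,\qquad g_i:=\lambda_i\,\partial_sj_i(\cdot,u_i).$$
The adjoint state $v_i$ is the solution of
$$-\Delta v_i-\dive(b_iv_i)=g_i\quad\text{in }\Omega_i,\qquad v_i\in H^1_0(\Omega_i).$$
On a smooth piece of interface between $\Omega_i$ and $\Omega_l$, the first order condition reads
\begin{equation}\label{e:fb}
|\nabla u_i||\nabla v_i|=|\nabla u_l||\nabla v_l|.
\end{equation}
If $b_i=0$ and $j_i(x,s)=f_i(x)s$, then $v_i=\lambda_iu_i$, and \eqref{e:fb} is the usual reflection law for the functions $\sqrt{\lambda_i}\,u_i$. This is the case of energies. In general, the Pohozaev identity contains the products $\partial_ru_i\,\partial_rv_i$ in place of squares, and these have no sign.

\subsection{Strategy of the proof}
In the one-phase problems of \cite{ACS,BMMTV}, a condition like \eqref{e:fb} is reduced to a variational one by showing that the state and the adjoint state become proportional after blowing up. This is done with the boundary Harnack principle, whose hypotheses come from the volume term in the cost. We make the same reduction, but \eqref{e:problem} has no volume term. There are no density estimates for a single cell, which may have thin necks and many components near a point. Moreover, there is no doubling inequality, so blow-up sequences need not be compact.

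Our starting point is the bound $\sup_{B_r(x)}\sum_iu_i\ge cr^2$. It implies that doubling holds on average over the dyadic scales. The rescalings at a point therefore generate probability measures on the space of blow-up limits that are invariant under dilation. The main step is to prove that, for such a measure, the ratio $\varphi=U_i/V_i$ of the limit states is almost surely locally constant. We do this with the functions
$$V_i\,\big(\cosh(\kappa(\varphi-\varphi_0))-1\big),\qquad\kappa>0.$$
They are subharmonic, and their growth exponent at infinity is at most that of $V_i$, whatever $\kappa$ is. On the other hand, where $\varphi$ is not constant their doubling constants diverge as $\kappa\to\infty$. The ergodic theorem shows that these two facts are incompatible.

Once $\varphi$ is locally constant, the Almgren or the Weiss formula applies to $\sqrt{U_iV_i}$, and invariance forces the limit to be homogeneous. Hence every point of $\Gamma$ looks like the vertex of a cone at most scales. Together with an $\eps$-regularity theorem, this is enough for a covering argument.

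Invariant distributions of blow-ups go back to Furstenberg's work on fractal measures (see \cite{Fur}), and they were recently used for Green functions in \cite{HM}. The covering argument is that of Cheeger and Naber \cite{CN}.

\subsection{Plan of the paper}
Section \ref{s:variation} collects basic properties of the states and the first variation. Section \ref{s:lip} contains the quadratic lower bound and the Lipschitz estimate. Blow-up limits are introduced in Section \ref{s:blowup} and are used in Section \ref{s:decomposition} to define regular points, whose smoothness is the subject of Section \ref{s:reg}. The ergodic argument is in Section \ref{s:ergodic}, and the size of the singular set is estimated in Section \ref{s:sing}.

\subsection{Notations}
We write $u=(u_1,\dots,u_N)$ and $v=(v_1,\dots,v_N)$. Functions in $H^1_0(A)$ are extended by zero, and suprema are essential suprema. Since the supports are disjoint, $|u|=\sum_iu_i=\max_iu_i$. We set
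$$M(x,r):=\sup_{B_r(x)}|u|.$$
The positive constants $c$ and $C$ may depend on the data and on the fixed optimal partition, but never on points or radii. For quasi-open sets we refer to \cite{HP}.

\section{State functions and first variation under inner perturbations}\label{s:variation}

\subsection{Equations with drift on quasi-open sets}
Fix a ball $B^*\supset\overline D$. For $b\in C^\infty(\overline{B^*};\R^d)$ let
$$a(\phi,\psi):=\int\nabla\phi\cdot\nabla\psi+(b\cdot\nabla\phi)\,\psi\,dx.$$
The operator $-\Delta+b\cdot\nabla$ has positive principal Dirichlet eigenvalue in $B^*$, and so does its adjoint. Solving the adjoint equation with boundary value $1$, we find a smooth function $\pi>0$ on $\overline{B^*}$ with $\dive(\nabla\pi+\pi b)=0$. Then
\begin{equation}\label{e:coercive}
a(\psi,\pi\psi)=\int\pi|\nabla\psi|^2\,dx\qquad\text{for every }\psi\in H^1_0(B^*).
\end{equation}
Multiplication by $\pi$ is an automorphism of $H^1_0(A)$ for every quasi-open $A\subset B^*$. By the Lax--Milgram theorem, the state and adjoint equations in $A$ are uniquely solvable. Testing with $\pi z_+$ gives the comparison principle: if $z\in H^1_0(B^*)$, $z_+\in H^1_0(A)$ and $a(z,\psi)\le0$ for all non-negative $\psi\in H^1_0(A)$, then $z\le0$.

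\begin{lemma}\label{l:states}
Let $f$ and $g$ lie between two positive constants. For a quasi-open set $A\subset B^*$, let $u_A,v_A\in H^1_0(A)$ satisfy $a(u_A,\psi)=\int f\psi$ and $a(\psi,v_A)=\int g\psi$ for all $\psi\in H^1_0(A)$. Then, with constants independent of $A$ and $\omega$:
\begin{enumerate}[\rm(i)]
\item $0\le u_A\le C$, and $a(u_A,\psi)\le\int_{\{u_A>0\}}f\psi$ for every non-negative $\psi\in H^1_0(B^*)$;
\item $c\,u_A\le v_A\le Cu_A$, and $\{u_A>0\}=A$ up to zero capacity;
\item if $\omega\subset A$ is quasi-open, then $z:=u_A-u_\omega\ge0$ and $c\int|\nabla z|^2\le\int z\le C\int|\nabla z|^2$.
\end{enumerate}
\end{lemma}
\begin{proof}
By comparison, $u_A\ge0$. For smooth $\psi\ge0$, test the equation with $\psi\min\{1,u_A/\delta\}$ and let $\delta\to0$. This gives the inequality in (i). Comparison then yields $u_\omega\le u_A\le u_{B^*}\le C$.

Let $u'$ be the solution in $A$ for another drift $b'$ and another source $f'$ of the same kind, with bilinear form $a'$. Put $\Phi(s)=1-e^{-ks}$. For bounded non-negative $\psi\in H^1_0(A)$, testing the equation of $u_A$ with $\Phi'(u_A)\psi$ gives
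$$a'(\Phi(u_A),\psi)=\int\Phi'(u_A)\,\psi\,\big(f+k|\nabla u_A|^2+(b'-b)\cdot\nabla u_A\big)\ge c\int\psi,$$
provided that $k$ is large. Hence $u'\le C\Phi(u_A)\le Cu_A$, and symmetrically $u_A\le Cu'$. We apply this to $v_A/\pi$, which solves the equation with drift $-b-2\nabla\pi/\pi$ and source $g/\pi$, and to the torsion function of $A$, whose positivity set is $A$. This proves (ii).

For (iii), take $g=1$ and consider $\ell(\psi):=\int f\psi-a(u_\omega,\psi)$. This functional is non-negative by (i), vanishes on $H^1_0(\omega)$, and equals $a(z,\cdot)$ on $H^1_0(A)$. By (ii), the number $\int z=a(z,v_A)=\ell(v_A)$ is comparable to
$$\ell(\pi u_A)=\ell(\pi z)=a(z,\pi z)=\int\pi|\nabla z|^2.\qedhere$$
\end{proof}

We denote by $a_i$ and $\pi_i$ the form and the weight associated with $b_i$. By (i) and assumption (b), $g_i$ lies between two positive constants, so
\begin{equation}\label{e:uv}
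c\,u_i\le v_i\le Cu_i.
\end{equation}
For the same reason, (iii) gives, for quasi-open sets $\omega\subset A\subset D$,
\begin{equation}\label{e:cost-energy}
c\int|\nabla(u_{i,A}-u_{i,\omega})|^2\le J_i(A)-J_i(\omega)\le C\int|\nabla(u_{i,A}-u_{i,\omega})|^2.
\end{equation}

\subsection{First variation of the cost}
The next computation is that of \cite[Section 2]{BMMTV}, with a drift and a nonlinear cost added.

\begin{lemma}[First variation]\label{l:variation}
Let $X\in C^\infty_c(D;\R^d)$. Set $\dot A:=(\dive X)\mathrm{Id}-DX-DX^T$ and $\dot b_i:=(\dive X)b_i+(Db_i)X-(DX)b_i$. Then
\begin{multline}\label{e:variation}
\sum_i\int\nabla u_i\cdot\dot A\nabla v_i-\big(f_iv_i+\lambda_ij_i(x,u_i)\big)\dive X\,dx\\
=\sum_i\int\big(v_i\nabla f_i+\lambda_i\nabla_xj_i(x,u_i)\big)\cdot X-v_i\,\dot b_i\cdot\nabla u_i\,dx.
\end{multline}
\end{lemma}
\begin{proof}
For small $t$, the map $\Psi_t=\mathrm{id}+tX$ is a diffeomorphism of $D$, so the sets $\Psi_t(\Omega_i)$ are admissible. The function $w_t:=u_{i,\Psi_t(\Omega_i)}\circ\Psi_t\in H^1_0(\Omega_i)$ solves $-\dive(A_t\nabla w_t)+b_{i,t}\cdot\nabla w_t=f_{i,t}$ in $\Omega_i$, where
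$$(A_t,\ b_{i,t},\ f_{i,t})=\det(D\Psi_t)\,\big(D\Psi_t^{-1}D\Psi_t^{-T},\ D\Psi_t^{-1}\,b_i\circ\Psi_t,\ f_i\circ\Psi_t\big)$$
and $D\Psi_t^{-1}$ denotes the inverse matrix. These coefficients are smooth in $t$ with values in $L^\infty$, and the operator is invertible at $t=0$. Hence $w_t$ has a derivative $\dot w\in H^1_0(\Omega_i)$ at $t=0$. Testing the differentiated equation with $v_i$, we get
$$\int g_i\dot w=a_i(\dot w,v_i)=\int v_i\dive(f_iX)-\nabla u_i\cdot\dot A\nabla v_i-v_i\,\dot b_i\cdot\nabla u_i.$$
Moreover,
$$\lambda_i\frac{d}{dt}\Big|_{t=0}J_i(\Psi_t(\Omega_i))=\int g_i\dot w+\lambda_i\nabla_xj_i(x,u_i)\cdot X+\lambda_ij_i(x,u_i)\dive X.$$
By minimality, the sum over $i$ of the left-hand sides is zero.
\end{proof}

\section{Non-degeneracy and Lipschitz continuity of the states}\label{s:lip}

We use two classical estimates \cite[Chapter 8]{GT}, for balls contained in $D$. A non-negative subsolution $w$ of $-\Delta w+b_i\cdot\nabla w=f_i$ in $B_\rho$, and a non-negative solution $h$, satisfy
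\begin{equation}\label{e:classical}
\sup_{B_{\rho/2}}w\le C\Big(\fint_{B_\rho}w^2\Big)^{1/2}+C\rho^2,\qquad\sup_{B_{2\rho/3}}h\le C\inf_{B_{2\rho/3}}h+C\rho^2.
\end{equation}
For the homogeneous equation the terms $C\rho^2$ can be omitted. By Lemma \ref{l:states}(i), each $u_i$ is a subsolution in all of $D$.

We also need the two-phase estimate of Caffarelli, Jerison and Kenig \cite{CJK} and its three-phase version. Neither requires continuity; see \cite{BV,Vel}.

\begin{theo}[\cite{CJK,BV,Vel}]\label{t:cjk}
There are $C_d,\eps_d>0$ with the following property. Let $w_1,w_2,w_3\in H^1(B_2)$ satisfy $0\le w_k\le1$, $\Delta w_k\ge-1$, and $w_kw_l=0$ a.e.\ for $k\ne l$. Put $I(w,\rho):=\int_{B_\rho}|\nabla w|^2|y|^{2-d}dy$. Then, for $0<\rho<1/2$,
$$I(w_1,\rho)\,I(w_2,\rho)\le C_d\rho^4\qquad\text{and}\qquad I(w_1,\rho)\,I(w_2,\rho)\,I(w_3,\rho)\le C_d\rho^{6+3\eps_d}.$$
\end{theo}

\subsection{Assigning a ball to one cell}
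Apart from Lemma \ref{l:variation}, minimality is used only in the following lemma. As in \cite[Section 3]{BMMTV}, the point is to turn a comparison of costs into a comparison of energies.

\begin{lemma}\label{l:ball}
Let $B_{2r}(x)\subset D$, and let $h$ solve $-\Delta h+b_i\cdot\nabla h=f_i$ in $B_r(x)$ with $h-u_i\in H^1_0(B_r(x))$. Then $h\ge u_i$ and
\begin{equation}\label{e:ball}
\fint_{B_r(x)}(h-u_i)^2\le Cs(s+r^2),\qquad\text{where}\quad s:=\sup_{B_{2r}(x)}\sum_{l\neq i}u_l.
\end{equation}
\end{lemma}
\begin{proof}
The inequality $h\ge u_i$ follows by comparison. Consider the partition $A_i=\Omega_i\cup B_r(x)$, $A_l=\Omega_l\setminus\overline B_r(x)$ for $l\ne i$, and set
$$P:=J_i(A_i)-J_i(\Omega_i),\qquad Q:=\sum_{l\ne i}\big(J_l(\Omega_l)-J_l(A_l)\big).$$
There is $\delta>0$ such that $c\le-\partial_kG\le C$ for all $k$ at all points within distance $2\delta$ of $(J_1(\Omega_1),\dots,J_N(\Omega_N))$. If $Q\le\delta$, minimality and the monotonicity of $G$ give $c\min\{P,\delta\}\le CQ$. Since $P$ is bounded, it follows that $P\le CQ$ in every case.

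Let $z_i=u_{i,A_i}-u_i$. On $H^1_0(B_r(x))$ we have $a_i(h-u_i,\cdot)=a_i(z_i,\cdot)$. Testing with $\pi_i(h-u_i)$ and using \eqref{e:coercive} and \eqref{e:cost-energy}, we obtain
$$\int_{B_r(x)}|\nabla(h-u_i)|^2\le C\int|\nabla z_i|^2\le CP.$$

For $l\ne i$, let $z_l=u_l-u_{l,A_l}$. Take a cut-off function $\eta\in C^\infty_c(B_{2r}(x))$ equal to $1$ near $\overline B_r(x)$, with $|\nabla\eta|\le C/r$. The function $z_l-\eta u_l$ belongs to $H^1_0(A_l)$, where $a_l(z_l,\cdot)$ vanishes. So $a_l(z_l,\pi_lz_l)=a_l(z_l,\pi_l\eta u_l)$, and
$$\int|\nabla z_l|^2\le C\int|\nabla(\eta u_l)|^2\le C\int_{B_{2r}(x)}\Big(\frac{u_l^2}{r^2}+u_l\Big).$$
The last step follows by testing the equation of $u_l$ with $\eta^2u_l$. By \eqref{e:cost-energy}, $Q\le Cr^{d-2}s(s+r^2)$. We conclude by the Poincar\'e inequality.
\end{proof}

\begin{coro}[Non-degeneracy]\label{c:nondeg}
If $B_r(x)\subset D$, then $M(x,r)\ge cr^2$.
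\end{coro}
\begin{proof}
Let $B_{2r}(x)\subset D$ and let $h$ be as above. By comparison, $h(y)\ge c(r^2-|y-x|^2)$. If $M(x,2r)\le\delta r^2$ with $\delta$ small, the left-hand side of \eqref{e:ball} is at least $cr^4$, while the right-hand side is at most $C\delta r^4$. So $\delta$ cannot be too small.
\end{proof}

\begin{lemma}[A dominant cell fills the ball]\label{l:cleanup}
There is $\eps_0>0$ with the following property. If $B_{8r}(x)\subset D$, $m:=\sup_{B_r(x)}u_i$ and
$$\sup_{B_{8r}(x)}\sum_{l\ne i}u_l+r^2\le\eps_0m,$$
then $u_i\ge cm$ a.e.\ in $B_r(x)$.
\end{lemma}
\begin{proof}
Let $y\in B_r(x)$ be a Lebesgue point of $u_i$ and let $\rho_k=3r\,8^{-k}$. Let $h_k$ be the function of Lemma \ref{l:ball} in $B_{\rho_k}(y)$, and set
$$m_k:=h_k(y),\qquad s_k:=\sup_{B_{2\rho_k}(y)}\sum_{l\ne i}u_l+\rho_k^2.$$
Then $\fint_{B_{\rho_k}(y)}(h_k-u_i)^2\le Cs_k^2$. Since $h_0\ge u_i$ and $B_r(x)\subset B_{2\rho_0/3}(y)$, the Harnack inequality gives $m_0\ge cm$ if $\eps_0$ is small. We claim that, for a suitable $C_1$ and for $\eps_0$ small,
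\begin{equation}\label{e:induction}
m_k\ge m_0/2\qquad\text{and}\qquad s_k\le C_1\eps_0m_02^{-k}\qquad\text{for all }k\ge0.
\end{equation}

Suppose that this holds up to the index $k$. By the Harnack inequality, $h_k\ge cm_0$ in $B_{\rho_k/2}(y)$. Hence the set $\{u_i=0\}$ occupies a fraction at most $C(s_k/m_0)^2$ of this ball. The other states are supported in that set, so \eqref{e:classical} yields
$$s_{k+1}\le Cs_k^2/m_0+C\rho_k^2,\qquad\text{where}\quad\rho_k^2\le C\eps_0m_0\,64^{-k}.$$
In $B_{\rho_{k+1}}(y)$, the function $h_k-h_{k+1}$ solves the homogeneous equation and lies between $0$ and $h_k-u_i$. Therefore $m_k-m_{k+1}\le Cs_k$. Choosing first $C_1$ large and then $\eps_0$ small, we obtain \eqref{e:induction} by induction.

Thus $h_k\ge cm_0$ in $B_{\rho_k/2}(y)$ for every $k$, and the averages of $(h_k-u_i)^2$ tend to zero. It follows that $u_i(y)\ge cm_0$.
\end{proof}

\subsection{The Lipschitz estimate}

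\begin{prop}\label{p:lip}
If $B_R(x_0)\subset D$, then $u$ and $v$ are Lipschitz in $B_{R/2}(x_0)$, with constant at most $CM(x_0,R)/R$.
\end{prop}
\begin{proof}
Put $\Lambda=M(x_0,R)/R$, so that $\Lambda\ge cR$. Fix $x\in B_{R/2}(x_0)$ and $r\le R/16$, and write $M=M(x,r)$. We claim that one of the following holds:
\begin{enumerate}[\rm(A)]
\item $u_i\ge cM$ a.e.\ in $B_{r/16}(x)$, for some $i$;
\item $M(x,r/16)\le M/16$;
\item $M\le C\Lambda r$.
\end{enumerate}
Suppose that (A) and (B) fail, and choose $i$ with $\sup_{B_{r/16}(x)}u_i>M/16$. We may assume that $r^2/M$ is smaller than any fixed constant, since otherwise (C) holds. By Lemma \ref{l:cleanup}, there is $l\ne i$ with $\sup_{B_{r/2}(x)}u_l\ge cM$. By \eqref{e:classical}, the averages of $u_i^2$ and $u_l^2$ over $B_r(x)$ are at least $cM^2$. So each of the two functions is positive on a definite fraction of $B_r(x)$, on which the other one vanishes. The Poincar\'e inequality gives
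$$\int_{B_r(x)}|\nabla u_k|^2\ge cM^2r^{d-2}\qquad\text{for }k=i,l.$$
Now $\Delta e^{u_k}\ge e^{u_k}(|\nabla u_k|^2+b_k\cdot\nabla u_k-f_k)\ge-C$ in $D$. Hence Theorem \ref{t:cjk} applies to the two functions $y\mapsto\big(e^{u_k(x+Ry/4)}-1\big)/(CM(x_0,R))$. With $\rho=4r/R$, it gives (C). The claim is proved.

We apply the claim to $r_k=16^{-k}R$, $k\ge1$. It shows that $M(x,r_k)\le C\Lambda r_k$ up to and including the first $k$ for which (A) holds. Suppose that there is such a $k$. Every test function supported in $B_{r_k/16}(x)$ is then bounded by a multiple of $u_i$, and so belongs to $H^1_0(\Omega_i)$. Thus $u_i$ and $v_i$ solve their equations in this ball, and the other components vanish there. Interior estimates and \eqref{e:uv} give $|\nabla u(x)|+|\nabla v(x)|\le C\Lambda$. If (A) never holds, then $|u|+|v|\le C\Lambda r$ a.e.\ in $B_r(x)$ for all small $r$.

In both cases, the precise representatives of $u$ and $v$ have pointwise Lipschitz constant at most $C\Lambda$ at $x$. This holds for every $x\in B_{R/2}(x_0)$, and the proposition follows.
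\end{proof}

From now on we identify $\Omega_i$ with the open set $\{x\in D:u_i(x)>0\}$. Then $\Gamma=\{x\in D:u(x)=0\}$, and $\Gamma$ has empty interior by Corollary \ref{c:nondeg}.

\section{Blow-up sequences and their limits}\label{s:blowup}

We fix a compact set $K\subset D$, on which constants may now depend, and set
$$r_0:=\tfrac18\dist(K,\partial D),\qquad\Gamma':=\Gamma\cap\{\dist(\cdot,K)\le r_0\}.$$
To have globally defined rescalings, we take $\chi\in C^\infty_c(D;[0,1])$ equal to $1$ on $\{\dist(\cdot,K)\le4r_0\}$, and we replace $u$ by $\chi u$ in the definition of $M$. This changes nothing for $x\in\Gamma'$ and $r\le r_0$. For $x\in\Gamma'$ and $r>0$, let
$$U_{x,r}(y):=\frac{(\chi u)(x+ry)}{M(x,r)},\qquad V_{x,r}(y):=\frac{(\chi v)(x+ry)}{M(x,r)},\qquad\xi_{x,r}:=\Big(x,\frac{r^2}{M(x,r)},U_{x,r},V_{x,r}\Big).$$
We regard $\xi_{x,r}$ as a point of the space
$$\XX:=\Big\{\xi=(x,\sigma,U,V)\in\Gamma'\times[0,\infty)\times C(\R^d;\R^N)^2\ :\ \sup_{B_1}|U|=1\Big\},$$
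which is Polish for the topology of locally uniform convergence. On $\XX$ we have the continuous maps
$$\mathsf m(\xi):=\sup_{B_2}|U|\ge1,\qquad S\xi:=\Big(x,\frac{4\sigma}{\mathsf m(\xi)},\frac{U(2\,\cdot)}{\mathsf m(\xi)},\frac{V(2\,\cdot)}{\mathsf m(\xi)}\Big),$$
and $S\xi_{x,r}=\xi_{x,2r}$.

\subsection{Compactness and limit equations}
Let $x\in\Gamma'$ and $r\le r_0$. For every $k\ge0$, the Lipschitz constants of $U_{x,r}$ and $V_{x,r}$ in $B_{2^k}$ are at most $C_k\sup_{B_{2^{k+1}}}|U_{x,r}|$. This is Proposition \ref{p:lip} when $2^{k+1}r\le r_0$. Otherwise it holds because $\chi u$ and $\chi v$ are Lipschitz and $M(x,r_0)\ge c$. By Corollary \ref{c:nondeg} and the Arzel\`a--Ascoli theorem,
\begin{equation}\label{e:compact}
\begin{gathered}
\text{a family of rescalings $\xi_{x,r}$ with $r\le r_0$ is relatively compact in $\XX$}\\
\text{if the functions $U_{x,r}$ are uniformly bounded on every ball.}
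\end{gathered}
\end{equation}

We denote by $\LL\subset\XX$ the set of all limits of sequences $\xi_{x_n,r_n}$ with $x_n\in\Gamma'$ and $r_n\to0$. It is closed, and $S(\LL)\subset\LL$.

\begin{prop}\label{p:limits}
Let $(x,\sigma,U,V)\in\LL$, and write $\bar f_i=f_i(x)$ and $\bar g_i=g_i(x)$. Then:
\begin{enumerate}[\rm(1)]
\item $U$ and $V$ are locally Lipschitz and vanish at $0$; moreover, $0\le cU_i\le V_i\le CU_i$, and $U_iU_l=0$ for $i\ne l$;
\item $-\Delta U_i=\sigma\bar f_i$ and $-\Delta V_i=\sigma\bar g_i$ in $\{U_i>0\}$;
\item for every $X\in C^\infty_c(\R^d;\R^d)$, with $\dot A$ as in Lemma \ref{l:variation},
$$\sum_i\int\nabla U_i\cdot\dot A\nabla V_i-\sigma(\bar f_iV_i+\bar g_iU_i)\dive X\,dy=0;$$
\item if $\sigma=0$ and $U_l\equiv0$ in $B_{8\rho}(y)$ for all $l\ne i$, then in $B_\rho(y)$ either $U_i\equiv0$ or $U_i>0$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\xi_{x_n,r_n}=(x_n,\sigma_n,U^n,V^n)$ be the approximating sequence. The gradients are locally uniformly bounded, so the drift terms in the rescaled equations are $O(r_n)$. This gives (1) and (2), while (4) follows from Lemma \ref{l:cleanup}.

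By Lemma \ref{l:states}(i), applied to $u_i$ and to $v_i/\pi_i$, the distributions $\Delta U_i^n$ and $\Delta V_i^n$ are locally bounded from below. They are therefore measures with locally bounded mass. Testing with a cut-off function times $U_i^n-U_i$, respectively $V_i^n-V_i$, we see that the convergence is strong in $H^1_{\rm loc}$.

Finally, we insert the field $r_nX((\cdot-x_n)/r_n)$ in \eqref{e:variation} and divide by $M(x_n,r_n)^2r_n^{d-2}$. The right-hand side becomes $O(r_n)$. Since $j_i(\cdot,0)=0$, the left-hand side converges to the expression in (3).
\end{proof}

\subsection{Limits with locally constant ratios}
We say that $\xi\in\LL$ is \emph{synchronized} if, for every $i$, the ratio $U_i/V_i$ is constant on each connected component of $\{U_i>0\}$. In this case we set
$$W_i:=\sqrt{U_iV_i},\qquad k_i:=\sigma\sqrt{\bar f_i\bar g_i}.$$
If $\sigma>0$, then (2) forces the ratio to be $\bar f_i/\bar g_i$. In all cases, $W$ is locally Lipschitz, $-\Delta W_i=k_i$ in $\{W_i>0\}$, and (3) becomes
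\begin{equation}\label{e:stationary}
\sum_i\int\nabla W_i\cdot\dot A\nabla W_i-2k_iW_i\dive X\,dy=0.
\end{equation}
This is the usual stationarity condition, so the formulas of Almgren and Weiss \cite{Weiss} apply. Put $H(r)=\int_{\partial B_r}|W|^2$ and, for $r\ge1$,
$$Y(\xi,r):=\begin{cases}\displaystyle\frac{r}{H(r)}\int_{B_r}|\nabla W|^2&\text{if }\sigma=0,\\[3mm]
\displaystyle\frac1{\sigma^2}\Big(\frac1{r^{d+2}}\int_{B_r}\big(|\nabla W|^2-2k\cdot W\big)-\frac{2H(r)}{r^{d+3}}\Big)&\text{if }\sigma>0.\end{cases}$$
In the first case $H(r)>0$, because $|W|^2$ is subharmonic and does not vanish identically in $B_1$. By scaling, $Y(S\xi,r)=Y(\xi,2r)$.

\begin{lemma}[Monotonicity formulas]\label{l:monotone}
If $\xi$ is synchronized, then $Y(\xi,\cdot)$ is non-decreasing on $[1,\infty)$. If it is constant, then $W$ is homogeneous in $\R^d\setminus B_1$.
\end{lemma}
\begin{proof}
The equations for $W_i$, and \eqref{e:stationary} with radial fields, give for a.e.\ $r$
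\begin{gather*}
\int_{B_r}\big(|\nabla W|^2-k\cdot W\big)=\int_{\partial B_r}W\cdot\partial_rW,\\
\int_{B_r}\big((d-2)|\nabla W|^2-2d\,k\cdot W\big)=r\int_{\partial B_r}\big(|\nabla W|^2-2k\cdot W-2|\partial_rW|^2\big).
\end{gather*}
It follows that $\partial_rY$ equals
$$\frac{2r}{H}\int_{\partial B_r}\Big|\partial_rW-\frac YrW\Big|^2\quad\text{if }\sigma=0,\qquad\frac{2}{\sigma^2r^{d+2}}\int_{\partial B_r}\Big|\partial_rW-\frac2rW\Big|^2\quad\text{if }\sigma>0.\qedhere$$
\end{proof}

\section{Regular and singular parts of the interface}\label{s:decomposition}

\begin{defi}
An element of $\LL$ is a \emph{two-plane solution} if $\sigma=0$ and there are indices $i\ne l$, a unit vector $e$, and positive numbers with $\alpha_i\beta_i=\alpha_l\beta_l$, such that
$$(U_i,V_i)=(\alpha_i,\beta_i)\,(y\cdot e)_+,\qquad(U_l,V_l)=(\alpha_l,\beta_l)\,(y\cdot e)_-,$$
and all other components vanish. A point $x\in\Gamma$ belongs to $\Reg(\Gamma)$ if $\xi_{x,r_n}$ converges to a two-plane solution along some sequence $r_n\to0$. We set $\Sing(\Gamma):=\Gamma\setminus\Reg(\Gamma)$.
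\end{defi}

This does not depend on the choice of the compact set $K\ni x$. By the normalization and Proposition \ref{p:limits}(1), the four slopes lie between two fixed positive constants.

\subsection{A Liouville theorem}
We need the following special case of \cite[Theorem 1.1]{TT}.

\begin{theo}[Tavares--Terracini]\label{t:TT}
Let $W\not\equiv0$ be a locally Lipschitz map on $\R^d$ whose components are non-negative, have disjoint positivity sets, and are harmonic where positive. Suppose that \eqref{e:stationary} holds with $k=0$. Then, outside a closed set of Hausdorff dimension at most $d-2$, the set $\{W=0\}$ is locally a $C^{1,\alpha}$ hypersurface, on which $|\nabla W|$ has the same non-zero limit from both sides.
\end{theo}

For the rest of the paper, $\eps:=\min\{\eps_d/3,1/10\}$, where $\eps_d$ is given by Theorem \ref{t:cjk}.

\begin{lemma}\label{l:liouville}
If $\xi\in\LL$, $\sigma=0$ and $\sup_{B_R}|U|=O(R^{1+\eps})$ as $R\to\infty$, then $\xi$ is a two-plane solution.
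\end{lemma}
\begin{proof}
Let $w_1,w_2,w_3\ge0$ be locally Lipschitz subharmonic functions on $\R^d$ that vanish at $0$, have disjoint positivity sets, and are $O(R^{1+\eps})$ in $B_R$. We claim that one of them is identically zero. Indeed, Theorem \ref{t:cjk} applied to $w_k(R\,\cdot)/(CR^{1+\eps})$ gives, for fixed $\rho$ and large $R$,
$$R^{-6-6\eps}\prod_kI(w_k,\rho)\le C(\rho/R)^{6+3\eps_d}.$$
Letting $R\to\infty$, we see that the product vanishes for every $\rho$.

Since $U(0)=0$, Proposition \ref{p:limits}(4) shows that at least two components $U_i$ and $U_l$ are non-trivial. By the claim, there are no others. If $U_i/V_i$ were not constant on $\{U_i>0\}$, then for some $t$ the functions $(U_i-tV_i)_+$, $(U_i-tV_i)_-$ and $U_l$ would contradict the claim. So $U_i/V_i$ is constant, and the same holds for $U_l/V_l$.

Theorem \ref{t:TT} now applies to $W$. By Proposition \ref{p:limits}(4), the two sides of each regular piece of $\{W=0\}$ carry different components. Therefore $W_i-W_l$ is harmonic outside a closed $\HH^{d-1}$-negligible set. Being locally Lipschitz, it is harmonic in $\R^d$, and by its growth it is linear.
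\end{proof}

\subsection{A growth criterion for regular points}

\begin{lemma}\label{l:propagation}
There are $L\in\mathbb N$ and $r_*\in(0,2^{-L-3}r_0]$ with the following property. If $y\in\Gamma'$, $r\le r_*$ and
\begin{equation}\label{e:growth}
M(y,2\rho)\le2^{1+\eps}M(y,\rho)
\end{equation}
for $\rho=r,2r,\dots,2^Lr$, then \eqref{e:growth} also holds for $\rho=2^{-k}r$, for every $k\ge1$.
\end{lemma}
\begin{proof}
By iteration, it suffices to treat $k=1$. If the statement fails, there are $y_n\in\Gamma'$ and $r_n\le2^{-n-3}r_0$ such that \eqref{e:growth} holds for $\rho=r_n,\dots,2^nr_n$, but not for $\rho=r_n/2$. Then $\sup_{B_R}|U_{y_n,r_n}|\le(2R)^{1+\eps}$ for $1\le R\le2^n$. By Corollary \ref{c:nondeg},
$$c\,4^nr_n^2\le M(y_n,2^nr_n)\le2^{(1+\eps)n}M(y_n,r_n),$$
so $r_n^2/M(y_n,r_n)\to0$. By \eqref{e:compact} and Lemma \ref{l:liouville}, a subsequence of $\xi_{y_n,r_n}$ converges to a two-plane solution. Along it, $M(y_n,r_n)/M(y_n,r_n/2)\to2$, which is a contradiction.
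\end{proof}

We say that $x\in\Gamma\cap K$ is \emph{regular at scale $r$} if $r\le r_*$ and
$$M(x,2\rho)\le2^{1+\eps/2}M(x,\rho)\qquad\text{for }\rho=r,2r,\dots,2^{L+2}r.$$
Clearly, every point of $\Reg(\Gamma)\cap K$ is regular at some scale.

\begin{lemma}\label{l:flat}
There is $c_1\in(0,1/2)$ such that, if $x$ is regular at scale $r$ and $y\in\Gamma\cap B_{c_1r}(x)$, then $M(y,r)\ge M(x,r)/2$ and
\begin{equation}\label{e:growth-all}
M(y,R)\le C(R/\rho)^{1+\eps}M(y,\rho)\qquad\text{for }0<\rho\le R\le r.
\end{equation}
Moreover, if $(x_n,r_n,y_n)$ is a sequence of such triples and $\rho_n/r_n\to0$, then a subsequence of $\xi_{y_n,\rho_n}$ converges to a two-plane solution. In particular, $\Gamma\cap B_{c_1r}(x)\subset\Reg(\Gamma)$, and $\Reg(\Gamma)$ is relatively open in $\Gamma$.
\end{lemma}
\begin{proof}
By Proposition \ref{p:lip}, $|M(y,\rho)-M(x,\rho)|\le Cc_1M(x,r)$ for $r\le\rho\le2^{L+1}r$. If $c_1$ is small, Lemma \ref{l:propagation} applies at $y$ and gives \eqref{e:growth-all}. Together with Corollary \ref{c:nondeg}, this yields $\rho^2/M(y,\rho)\le C(\rho/r)^{1-\eps}$. The rest follows from \eqref{e:compact} and Lemma \ref{l:liouville}.
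\end{proof}

\section{Smoothness of \texorpdfstring{$\Reg(\Gamma)$}{Reg}}\label{s:reg}

\subsection{\texorpdfstring{$C^{1,\alpha}$}{C1,alpha} regularity}
We first show that the ratios $u_i/v_i$ are H\"older continuous along the interface. This turns \eqref{e:fb} into a transmission condition. We derive it by differentiating measures, as in \cite{TT}, and we then use a jump function, as in \cite{Eng}.

\begin{theo}\label{t:reg}
There are $\alpha,c_2>0$ such that, if $x$ is regular at scale $r$, then in $B_{c_2r}(x)$ the set $\Gamma$ is a $C^{1,\alpha}$ graph separating two different cells, and
$$\HH^{d-1}(\Gamma\cap B_{c_2r}(x))\le Cr^{d-1}.$$
On this graph \eqref{e:fb} holds, and both its sides are positive.
\end{theo}
\begin{proof}
We rescale, and we write $u,v,\Omega_i,\Gamma,M$ for $U_{x,r}$, $V_{x,r}$ and the corresponding objects. All constants below are independent of $x$ and $r$. Accordingly, in compactness arguments $x$ and $r$ may vary along the sequence, as Lemma \ref{l:flat} allows. In $B_1$, the functions $u$ and $v$ have Lipschitz constant at most $C$, and $|\Delta u_i|+|\Delta v_i|\le C$ in $\Omega_i\cap B_1$. Moreover,
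\begin{equation}\label{e:two-sided}
c\rho^{1+\eps}\le M(y,\rho)\le C\rho\qquad\text{for }y\in\Gamma\cap B_{c_1},\ \rho\le1/2.
\end{equation}

\noindent\textbf{Step 1. The two cells.}
By Lemma \ref{l:flat}, we can choose $\rho_0\in(0,c_1/4)$ so that, for $y\in\Gamma\cap B_{c_1}$ and $\rho\le\rho_0$, the rescaling at $(y,\rho)$ is as close as we wish in $B_2$ to a two-plane solution. Then $\sup_{B_\rho(y)}u_i/M(y,\rho)$ is bounded below for two indices $i$, and is as small as we wish for the others. By continuity, this pair of indices does not depend on $\rho$. It is also the same for all $y\in\Gamma_0:=\Gamma\cap B_{\rho_0/2}$, because $B_{\rho_0/2}\subset B_{\rho_0}(y)$ and $M(y,\rho_0)\le CM(0,\rho_0/2)$. We call these indices $1$ and $2$.

\medskip\noindent\textbf{Step 2. The ratios.}
For $i\in\{1,2\}$, $y\in\Gamma_0$ and $\rho\le\rho_0$, let
$$E(\rho):=\min_{t\in\R}\ \sup_{B_\rho(y)}|u_i-tv_i|,$$
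and let $t(\rho)$ be a minimizer. By \eqref{e:uv}, $|t(\rho)|\le C$. We claim that there are $\vartheta\in(0,1/4)$ and $\rho_1>0$ such that
\begin{equation}\label{e:decay}
E(\vartheta\rho)\le\vartheta^{3/2}\max\{E(\rho),\rho^{3/2}\}\qquad\text{for }\rho\le\rho_1.
\end{equation}
Suppose that \eqref{e:decay} fails along $y_n$ and $\rho_n\to0$. We may assume that the rescalings at $(y_n,\rho_n)$ converge to a two-plane solution with $V_i(w)=\beta_i(w\cdot e)_+$. Set
$$z_n(w):=\frac{(u_i-t(\rho_n)v_i)(y_n+\rho_nw)}{\max\{E(\rho_n),\rho_n^{3/2}\}}.$$
In $B_1$ we have $|z_n|\le1$. Also, $|\Delta z_n|\le C\rho_n^{1/2}$ in the rescaled cell and $z_n=0$ outside it, so $\Delta|z_n|\ge-o(1)$. The rescaled cell contains $B_1\cap\{w\cdot e\ge o(1)\}$ and is disjoint from $B_1\cap\{w\cdot e\le-o(1)\}$. A barrier gives $|z_n|\le C(w\cdot e)_++o(1)$ in $B_{1/2}$.

Hence a subsequence of $z_n$ converges uniformly in $B_{1/2}$ to a function $z$ with $|z|\le1$, harmonic in $\{w\cdot e>0\}$ and zero elsewhere. For some $\lambda\in\R$ we have $|z-\lambda(w\cdot e)_+|\le C_d|w|^2$ in $B_{1/4}$. Subtracting from $z_n$ the rescaling of $v_i$ multiplied by $\lambda/\beta_i$, we get
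$$E(\vartheta\rho_n)\le\big(C_d\vartheta^2+o(1)\big)\max\{E(\rho_n),\rho_n^{3/2}\}.$$
This is a contradiction if $C_d\vartheta^{1/2}<1$, and \eqref{e:decay} follows.

Iterating, we find $E(\rho)\le C\rho^{3/2}$. Since $\sup_{B_\rho(y)}v_i\ge c\rho^{1+\eps}$, we have $|t(\rho)-t(\rho')|\le C\rho^{1/2-\eps}$ for $\rho/2\le\rho'\le\rho$. So $t(\rho)$ has a limit $t_i(y)$ as $\rho\to0$, and
\begin{equation}\label{e:ratio}
\sup_{B_\rho(y)}|u_i-t_i(y)v_i|\le C\rho^{3/2-\eps}.
\end{equation}
By \eqref{e:uv}, $c\le t_i\le C$. Using \eqref{e:ratio} at two points of $\Gamma_0$, we see that $t_i$ is H\"older continuous with exponent $1/2-2\eps\ge3/10$. The same is true for $q:=\sqrt{t_1/t_2}$.

\medskip\noindent\textbf{Step 3. The transmission condition.}
By Lemma \ref{l:states}(i), $\Delta u_i$ is the sum of a bounded function and a non-negative measure $\mu_i$ supported on $\Gamma$. The Lipschitz bound gives $\mu_i(B_\rho(y))\le C\rho^{d-1}$.

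Fix $y\in\Gamma_0$. Every sequence $\rho\to0$ has a subsequence along which the rescalings at $y$ converge to a two-plane solution. By \eqref{e:ratio} and \eqref{e:two-sided}, its slopes satisfy $\alpha_i=t_i(y)\beta_i$. Since $\alpha_1\beta_1=\alpha_2\beta_2$, we get $\alpha_1/\alpha_2=q(y)$. The rescalings of $\mu_i$ converge weakly to $\alpha_i\HH^{d-1}$ restricted to $e^\perp$, and this measure does not charge $\partial B_1$. Therefore
$$\lim_{\rho\to0}\frac{\mu_1(B_\rho(y))}{\mu_2(B_\rho(y))}=q(y)\qquad\text{for every }y\in\Gamma_0.$$
By the Besicovitch differentiation theorem, $\mu_1=q\,\mu_2$ on $\Gamma_0$.

\medskip\noindent\textbf{Step 4. Conclusion.}
For $y\in\Gamma\cap B_{\rho_0/4}$ let $z:=u_1-q(y)u_2$. By Steps 2 and 3, $|\Delta z|(B_\rho(y))\le C\rho^{d-1+3/10}$ for $\rho\le\rho_0/4$. So $z$ differs from its harmonic replacement in $B_\rho(y)$ by at most $C\rho^{13/10}$ on average. The Campanato iteration gives a vector $\zeta(y)$, with $|\zeta(y)|\le C$, such that
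$$\fint_{B_\rho(y)}|z(w)-\zeta(y)\cdot(w-y)|\,dw\le C\rho^{13/10}.$$
By Step 1 and \eqref{e:two-sided}, $\fint_{B_\rho(y)}|z|\ge c\rho^{1+\eps}$. Taking a fixed small $\rho$, we deduce that $|\zeta(y)|\ge c$. As $z$ is Lipschitz, the integral estimate also implies
$$|z(w)-\zeta(y)\cdot(w-y)|\le C|w-y|^{1+\alpha},\qquad\alpha:=\frac{3}{10(d+1)}.$$
Put $\nu(y)=\zeta(y)/|\zeta(y)|$. A point $w$ near $y$ thus belongs to $\Omega_1$ if $\nu(y)\cdot(w-y)>C|w-y|^{1+\alpha}$, and to $\Omega_2$ if $\nu(y)\cdot(w-y)<-C|w-y|^{1+\alpha}$. Since the cells are disjoint, this forces $|\nu(y)-\nu(y')|\le C|y-y'|^\alpha$.

In a small cylinder with axis $\nu(0)$, every segment parallel to the axis goes from $\Omega_2$ to $\Omega_1$, and so meets $\Gamma$ at some point $y$. By the conditions at $y$, the two parts of the segment lie in $\Omega_2$ and in $\Omega_1$. Hence $\Gamma$ is a $C^{1,\alpha}$ graph in the cylinder, with uniform bounds. By Schauder estimates, $u_i$ and $v_i$ are $C^{1,\alpha}$ up to $\Gamma$. There we have $|\nabla u_1|=q|\nabla u_2|=|\zeta|>0$ and $|\nabla u_i|=t_i|\nabla v_i|$, which gives \eqref{e:fb}.
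\end{proof}

\subsection{Higher regularity}
We use two known results, for $k\ge1$ and $0<\alpha<1$.
\begin{itemize}
\item (De Silva--Savin \cite[Theorems 2.4 and 3.1]{DS}.) Let $h>0$ be harmonic, and let $\Delta w\in C^{k-1,\alpha}$ up to the boundary. If $h$ and $w$ vanish continuously on a $C^{k,\alpha}$ portion of the boundary, then $w/h$ is $C^{k,\alpha}$ up to that portion.
\item (Miranda; see \cite[Theorem 6.24]{LdC}.) If $O$ is a bounded $C^{k,\alpha}$ domain and $F\in C^{k-1,\alpha}(\overline O)$, then the Newtonian potential of $F\ind_O$ belongs to $C^{k+1,\alpha}(\overline O)$.
\end{itemize}

\begin{prop}\label{p:smooth}
$\Reg(\Gamma)$ is a hypersurface of class $C^\infty$.
\end{prop}
\begin{proof}
Suppose that near $x$ the set $\Gamma$ is a $C^{k,\alpha}$ hypersurface separating $\Omega_1$ from $\Omega_2$. For $k=1$ this is Theorem \ref{t:reg}. By Schauder estimates, $u_i$, and then $g_i$ and $v_i$, are $C^{k,\alpha}$ in $\Omega_i$ up to $\Gamma$. So $\Delta u_i$ and $\Delta v_i$ are $C^{k-1,\alpha}$. Dividing $u_i$ and $v_i$ by the same harmonic function $h$, we find that $t_i=u_i/v_i$, and hence $q$, is $C^{k,\alpha}$ on $\Gamma$.

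Choose a small $C^{k,\alpha}$ domain $O\subset\Omega_2$ that coincides with $\Omega_2$ near $x$. Let $\tilde q\in C^{k,\alpha}(\overline O)$ be harmonic and equal to $q$ on $\Gamma$ near $x$. The function $z:=u_1-\tilde q\,u_2$ is $C^1$ near $x$, with $\nabla z\ne0$, and $\Delta z$ is $C^{k-1,\alpha}$ up to $\Gamma$ from each side. Near $x$ we can therefore write $\Delta z=F_0+F\ind_O$, with $F_0\in C^{k-1,\alpha}_c(\R^d)$ and $F\in C^{k-1,\alpha}(\overline O)$. By Miranda's theorem, $z$ is $C^{k+1,\alpha}$ in $\overline O$ near $x$. Applying the implicit function theorem to a $C^{k+1,\alpha}$ extension of $z|_{\overline O}$, we conclude that $\Gamma$ is $C^{k+1,\alpha}$ near $x$.
\end{proof}

\section{Homogeneity at almost every scale}\label{s:ergodic}

\subsection{Invariant measures on the blow-up limits}
Let $r_k:=2^{-k}r_0$. For $x\in\Gamma'$ and $n\ge1$, consider the probability measure on $\XX$
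$$\PP_{x,n}:=\frac1n\sum_{k=1}^n\delta_{\xi_{x,r_k}}.$$

\begin{lemma}\label{l:invariant}
The family $\{\PP_{x,n}\}$ is tight. There is a constant $C_*$ such that every weak limit $\PP$ of a sequence $\PP_{x_h,n_h}$ with $n_h\to\infty$ is $S$-invariant and satisfies
$$\PP(\LL)=1,\qquad\int\log\mathsf m\,d\PP\le C_*.$$
\end{lemma}
\begin{proof}
For every $l\ge0$ the following sum telescopes, and Corollary \ref{c:nondeg} gives
$$\int\log\mathsf m(S^l\xi)\,d\PP_{x,n}=\frac1n\log\frac{M(x,2^lr_0)}{M(x,2^lr_n)}\le\frac1n\log\frac{\|u\|_{L^\infty}}{c\,r_n^2}\le C_*.$$
Let $\eta>0$. By Markov's inequality, outside a set of $\PP_{x,n}$-measure at most $\eta$ we have $\log\mathsf m(S^l\xi)\le2^{l+1}C_*/\eta$ for all $l$. Since
\begin{equation}\label{e:product}
\sup_{B_{2^k}}|U|=\prod_{l<k}\mathsf m(S^l\xi),
\end{equation}
tightness follows from \eqref{e:compact}. The measures $S_\#\PP_{x,n}$ and $\PP_{x,n}$ differ by at most $2/n$ in total variation and $S$ is continuous, so $\PP$ is invariant. For every $k$, the closure of $\{\xi_{x,r}:x\in\Gamma',\,r\le r_k\}$ has $\PP$-measure one, and $\LL$ is the intersection of these closures. The integral bound passes to the limit because $\log\mathsf m$ is continuous and non-negative.
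\end{proof}

\subsection{An ergodic substitute for the boundary Harnack principle}

\begin{theo}\label{t:ergodic}
Let $\PP$ be an $S$-invariant probability measure on $\LL$ with $\int\log\mathsf m\,d\PP<\infty$. Then $\PP$-almost every $\xi$ is synchronized.
\end{theo}
\begin{proof}
Fix $i$. For $\xi\in\LL$, the function $\varphi:=U_i/V_i$ is bounded and real analytic in $\{U_i>0\}$. Let $O$ be the union of the components on which $\varphi$ is not constant. Then $\nabla\varphi\ne0$ a.e.\ in $O$. Set $\varphi_0:=\bar f_i/\bar g_i$ and, for $\kappa\ge1$,
$$F(t):=\cosh\big(\kappa(t-\varphi_0)\big)-1,\qquad\psi_\kappa:=V_i\,F(\varphi)\,\ind_O.$$

\noindent\textbf{Step 1. The function $\psi_\kappa$ is a subsolution.}
In $O$ we compute
\begin{align*}
\Delta\psi_\kappa&=V_iF''(\varphi)|\nabla\varphi|^2+F'(\varphi)\Delta U_i+\big(F(\varphi)-\varphi F'(\varphi)\big)\Delta V_i\\
&=V_iF''(\varphi)|\nabla\varphi|^2-\sigma\bar g_i\big(F(\varphi)+(\varphi_0-\varphi)F'(\varphi)\big).
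\end{align*}
By convexity, the last bracket is at most $F(\varphi_0)=0$. Moreover, $F''\ge\kappa^2F$. Since $0\le\psi_\kappa\le C_\kappa U_i$ and $U_i=0$ on $\partial O$, the function $\psi_\kappa$ is continuous. It is therefore subharmonic in $\R^d$, and
\begin{equation}\label{e:subsolution}
\Delta\psi_\kappa\ge\kappa^2|\nabla\varphi|^2\psi_\kappa\ind_O\qquad\text{in }\R^d.
\end{equation}

\noindent\textbf{Step 2. Its doubling constant diverges.}
Let $\mathcal A:=\{\xi\in\LL:O\cap B_1\ne\emptyset\}$. We define
$$h_\kappa(\xi):=\log\Big(\fint_{B_2}\psi_\kappa\Big/\fint_{B_1}\psi_\kappa\Big)\quad\text{on }\mathcal A,\qquad h_\kappa:=0\quad\text{on }\LL\setminus\mathcal A.$$
By subharmonicity, $h_\kappa\ge0$. Convergence in $\LL$ implies $C^1$ convergence on compact subsets of $\{U_i>0\}$. Hence $\mathcal A$ is relatively open and, by Fatou's lemma, the two averages are lower semicontinuous in $\xi$. In particular, $h_\kappa$ is a Borel function.

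Testing \eqref{e:subsolution} with a cut-off function and using the mean value inequality, we get
$$\kappa^2\int_{O\cap B_1}|\nabla\varphi|^2\psi_\kappa+\sup_{B_1}\psi_\kappa\le C_d\fint_{B_2}\psi_\kappa.$$
We split $O\cap B_1$ according to whether $|\nabla\varphi|^2\ge1/\kappa$ or not. This gives
$$\fint_{B_1}\psi_\kappa\le C_d\Big(\frac1\kappa+\big|\{y\in O\cap B_1:|\nabla\varphi|^2<1/\kappa\}\big|\Big)\fint_{B_2}\psi_\kappa.$$
Consequently, $h_\kappa(\xi)\to+\infty$ as $\kappa\to\infty$, for every $\xi\in\mathcal A$.

\medskip\noindent\textbf{Step 3. Its mean doubling constant is bounded.}
We have $S(\mathcal A)\subset\mathcal A$. The function $\psi_\kappa$ associated with $S\xi$ is $\psi_\kappa(2\,\cdot)/\mathsf m(\xi)$. So, for $\xi\in\mathcal A$, the bound $\psi_\kappa\le C_\kappa|U|$ and \eqref{e:product} yield
$$\sum_{l<n}h_\kappa(S^l\xi)=\log\Big(\fint_{B_{2^n}}\psi_\kappa\Big/\fint_{B_1}\psi_\kappa\Big)\le C(\kappa,\xi)+\sum_{l<n}\log\mathsf m(S^l\xi).$$
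By invariance, the sets $S^{-l}(\mathcal A)\setminus\mathcal A$ are negligible. Hence the sum on the left vanishes for almost every $\xi\notin\mathcal A$. We divide by $n$ and apply Birkhoff's ergodic theorem to $\log\mathsf m$ and to the truncations of $h_\kappa$. Integrating the limits, we obtain
$$\int h_\kappa\,d\PP\le\int\log\mathsf m\,d\PP\qquad\text{for every }\kappa\ge1.$$

By Step 2 and Fatou's lemma, $\PP(\mathcal A)=0$. Then $\PP(S^{-l}(\mathcal A))=0$ for every $l$. This means that, almost surely, $O$ meets none of the balls $B_{2^l}$.
\end{proof}

\begin{coro}\label{c:homogeneous}
Under the assumptions of Theorem \ref{t:ergodic}, for $\PP$-almost every $\xi$ the function $U$ is homogeneous, of degree $\log_2\mathsf m(\xi)>0$.
\end{coro}
\begin{proof}
By Lemma \ref{l:monotone}, almost surely $Y(S^l\xi,1)=Y(\xi,2^l)\ge Y(\xi,1)$. The two ends of this inequality have the same distribution, so they are almost surely equal. Hence $W$ is almost surely homogeneous outside $B_1$. By invariance, it is almost surely homogeneous outside $B_{2^{-l}}$ for every $l$, that is, in all of $\R^d$. The components of $\{W_i>0\}$ are then cones, and on each of them $U_i$ is a multiple of $W_i$. The degree is positive because $U$ is continuous, non-trivial and zero at the origin.
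\end{proof}

\subsection{Back to the optimal partition}
We say that $\xi\in\XX$ is \emph{$(\delta,\Lambda)$-conical} if there is a continuous map $Z:\R^d\to\R^N$, homogeneous of some degree in $(0,\Lambda]$, with $\sup_{B_{1/\delta}}|U-Z|<\delta$. This is an open condition in $\XX$.

\begin{prop}\label{p:conical}
For every $\eta>0$ there is $\Lambda>0$ with the following property. For every $\delta>0$ there is $n_0$ such that, for all $x\in\Gamma'$ and $n\ge n_0$,
$$\#\big\{k\in\{1,\dots,n\}\ :\ \xi_{x,r_k}\text{ is not $(\delta,\Lambda)$-conical}\big\}\le\eta n.$$
\end{prop}
\begin{proof}
Take $\Lambda=2C_*/(\eta\log2)$, and suppose that the statement fails for some $\delta$. The set $\mathcal B$ of non-conical elements is closed, so Lemma \ref{l:invariant} produces a limit measure with $\PP(\mathcal B)\ge\eta$. But Corollary \ref{c:homogeneous} and Markov's inequality give $\PP(\mathcal B)\le\PP(\log_2\mathsf m>\Lambda)\le\eta/2$.
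\end{proof}

\section{Minkowski dimension of \texorpdfstring{$\Sing(\Gamma)$}{Sing}}\label{s:sing}

\begin{theo}[Dimension of the singular set]\label{t:sing}
For every compact set $K\subset D$, the set $\Sing(\Gamma)\cap K$ has upper Minkowski dimension at most $d-2$, and $\HH^{d-1}(\Gamma\cap K)<\infty$.
\end{theo}

The proof combines Proposition \ref{p:conical} with the following lemma.

\begin{lemma}[Cone splitting]\label{l:splitting}
For every $\Lambda>0$ and $\theta\in(0,1)$ there is $\delta\in(0,r_*]$ with the following property. Let $B$ be a ball of radius $r\le\delta$. Consider the points $x\in\Gamma\cap K\cap B$ that are not regular at scale $r$ and for which $\xi_{x,r}$ is $(\delta,\Lambda)$-conical. They all lie within distance $\theta r$ of a single affine subspace of dimension $d-2$.
\end{lemma}
\begin{proof}
Suppose not. Then there are $\delta_n\to0$, radii $\rho_n\le\delta_n$, and points $x_n^0,\dots,x_n^{d-1}$ as in the statement, lying in a ball of radius $\rho_n$, each at distance at least $\theta\rho_n$ from the affine span of the preceding ones. For $1\le R\le1/\delta_n$ we have
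$$\sup_{B_R}|U_{x_n^p,\rho_n}|\le2R^\Lambda+1.$$
In particular, the numbers $M(x_n^p,\rho_n)$, $p=0,\dots,d-1$, are comparable to each other. Up to a subsequence, $\xi_{x_n^0,\rho_n}\to\xi\in\LL$ and $(x_n^p-x_n^0)/\rho_n\to y^p$, where $y^0=0$ and $y^1,\dots,y^{d-1}$ are linearly independent. The limit $U$ is homogeneous about each $y^p$, of some degree $\gamma_p\in[0,\Lambda]$.

Composing the dilations about $0$ and about $y^p$, we find
$$U(y+ty^p)=(1+t)^{\gamma_0-\gamma_p}U(y)\qquad\text{for }t>-1.$$
Applying this with $t=1/2$ and then with $t=-1/2$, we get $\gamma_p=\gamma_0$. So $U$ is invariant along a hyperplane $e^\perp$, and
$$U(y)=(y\cdot e)_+^{\gamma_0}\,U(e)+(y\cdot e)_-^{\gamma_0}\,U(-e).$$
Since $U$ is non-trivial, locally Lipschitz and zero at the origin, $\gamma_0\ge1$. Since its components are superharmonic where positive, $\gamma_0\le1$. Hence $M(x_n^0,2^{l+1}\rho_n)/M(x_n^0,2^l\rho_n)\to2$ for every $l$. For large $n$, the point $x_n^0$ is then regular at scale $\rho_n$, which is a contradiction.
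\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{t:sing}]
Fix $s\in(d-2,d-1)$ and let $\tau:=(s-d+2)/2$. For $\theta\in(0,1)$, a subset of a ball of radius $\rho$ can be covered by $C_d\theta^{-d}$ balls of radius $\theta\rho$. If it lies within distance $\theta\rho$ of a $(d-2)$-dimensional affine subspace, then $C_d\theta^{2-d}$ balls are enough.

We choose the parameters in the following order. First, we take $\theta=2^{-p}$ with $p\in\mathbb N$ so large that $2C_d\le\theta^{-\tau}$. Next, we take $\Lambda$ from Proposition \ref{p:conical} with $\eta=\tau/(2p)$, and $\delta$ from Lemma \ref{l:splitting}. Finally, we set $\rho_m:=\theta^mr_0=r_{pm}$ and fix $m_0\ge1$ with $\rho_{m_0}\le\delta$. For $n\ge m_0$, let
$$\Sigma_n:=\big\{x\in\Gamma\cap K\ :\ x\text{ is not regular at any scale }\rho_m\text{ with }m_0\le m<n\big\}.$$

To each $x\in\Sigma_n$ we associate the set of indices $m\in[m_0,n)$ for which $\xi_{x,\rho_m}$ is not $(\delta,\Lambda)$-conical. This divides $\Sigma_n$ into at most $2^n$ classes. By Proposition \ref{p:conical}, for large $n$ each of these index sets has at most $\eta pn=\tau n/2$ elements.

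We cover a given class by balls of radius $\rho_{m_0}$ and refine the covering one scale at a time. In passing from $\rho_m$ to $\rho_{m+1}$, each ball is replaced by at most $C_d\theta^{-d}$ balls if $m$ belongs to the index set. Otherwise, by Lemma \ref{l:splitting}, it is replaced by at most $C_d\theta^{2-d}$ balls. Altogether, $\Sigma_n$ is covered by at most
\begin{equation}\label{e:covering}
C\,(2C_d)^n\,\theta^{(2-d)n}\,\theta^{-\tau n}\le C\theta^{-sn}
\end{equation}
balls of radius $\rho_n$, where $C$ may depend on $s$. By Lemma \ref{l:flat}, $\Sing(\Gamma)\cap K\subset\Sigma_n$ for every $n$. So the upper Minkowski dimension of this set is at most $s$, and $s>d-2$ was arbitrary.

It remains to estimate the area. We have $\Sigma_{m_0}=\Gamma\cap K$, and $\bigcap_n\Sigma_n$ is $\HH^{d-1}$-negligible by \eqref{e:covering}. The points of $\Sigma_n\setminus\Sigma_{n+1}$ are regular at scale $\rho_n$. By \eqref{e:covering}, this set is covered by $C\theta^{-sn}$ balls of radius $c_2\rho_n$ centered on it. Theorem \ref{t:reg} then gives
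$$\HH^{d-1}(\Gamma\cap K)\le C\sum_{n\ge m_0}\theta^{(d-1-s)n}<\infty.\qedhere$$
\end{proof}

\end{document}
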